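\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title{Multiresolution analysis and multi-parameter jump inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
L\'epingle's variational inequality and its endpoint, the jump inequality,
quantify the pointwise convergence of martingales and ergodic averages. Unlike
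maximal and oscillation inequalities, they do not pass to several parameters by
iteration. We prove both of them in any number of parameters, in the full range
of exponents, for commuting filtrations, for averages over rectangles and for
ergodic averages of commuting transformations. The chain of parameters along
which the fluctuations are counted may depend on the point. The proof uses an
entangled multiresolution analysis generated by the function itself. An example
shows that the martingale result fails without commutation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General background: quantitative forms of pointwise convergence}

Let $u$ be a function on a partially ordered set, with values in a normed space.
Its \emph{jump counting function} and \emph{$r$-variation} are
\begin{align*}
N_\lambda(u)&:=\sup\big\{K:\ \exists\, s^1\le t^1\le s^2\le\dots\le s^K\le t^K,\
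 |u(t^k)-u(s^k)|>\lambda\ \ \forall k\big\},\\
V^r(u)&:=\sup_{K}\ \sup_{t^0\le\dots\le t^K}
 \Big(\sum_{k=1}^K|u(t^k)-u(t^{k-1})|^r\Big)^{1/r}.
\end{align*}
For a family of operators $T_t$, we write $Tf$ for $t\mapsto T_tf(x)$ and ask
whether
\begin{equation}\label{eq:goal}
\sup_{\lambda>0}\big\|\lambda N_\lambda(Tf)^{1/2}\big\|_{p}+\|V^r(Tf)\|_{p}
\lesssim\|f\|_p,\qquad 1<p<\infty,\quad r>2.
\end{equation}
The suprema over chains are taken separately at each point $x$.

\subsubsection{Classical theory}
For one-parameter martingales, the variational half of \eqref{eq:goal} is due to
L\'epingle \cite{Le}, and the jump inequality goes back to Pisier--Xu \cite{PX}
and Bourgain \cite{Bo}. Ergodic and differentiation averages were treated by
Bourgain \cite{Bo} and Jones--Kaufman--Rosenblatt--Wierdl \cite{JKRW}; see
\cite{JSW,MSZ} for the subsequent theory. The variational bound fails at $r=2$
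(see \cite{JW}), and the jump inequality is its substitute at this endpoint.

\subsubsection{Product space theory}
Now let $t=(t_1,\dots,t_d)$, with the coordinatewise order, and let
$T_t=T^1_{t_1}\cdots T^d_{t_d}$. The basic convergence theorems are those of
Jessen--Marcinkiewicz--Zygmund \cite{JMZ} for the averages
\begin{equation}\label{eq:rect}
A_tf(x):=\frac1{t_1\cdots t_d}\int_{[0,t_1]\times\dots\times[0,t_d]}f(x+y)\ud y,
\qquad t\in(0,\infty)^d,
\end{equation}
of Dunford \cite{Du} and Zygmund \cite{Zy} for the ergodic averages
\begin{equation}\label{eq:erg}
B_mf:=\frac1{m_1\cdots m_d}\sum_{0\le n_i<m_i}
 f\circ\tau_1^{n_1}\circ\dots\circ\tau_d^{n_d},\qquad m\in\{1,2,\dots\}^d,
\end{equation}
and of Cairoli \cite{Cai} for martingales. All three rest on iterating a
one-parameter maximal inequality.

\subsubsection{Entangled scales}
Iteration also breaks down when the scales are tied to each other, as for the
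Zygmund dilations $(\delta_1x_1,\delta_2x_2,\delta_1\delta_2x_3)$. For singular
integrals of this type, Hyt\"onen--Li--Martikainen--Vuorinen \cite{HLMV}
introduced a multiresolution analysis that is not a tensor product. See
\cite{FLM} for a flag version, and \cite{Re,Ma} for recent endpoint bounds for
related maximal functions. We treat a problem
in which the scales are unconstrained, but the choices made at each point entangle
them.

\subsection{Several parameters; existing results in this setting}
A fixed chain of parameters gives a one-parameter family, and nested rectangles
were studied in this way by Jones--Rosenblatt--Wierdl \cite{JRW}. The closest work
to ours is that of Mirek--Szarek--Wright \cite{MSW}. They prove multi-parameter
\emph{oscillation} inequalities, including one for \eqref{eq:erg}; see also
\cite{BMSW}. An oscillation inequality measures the fluctuations within the boxes
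of a chain that is the same for all points. The increments along such a chain are
linear operators, so the remaining parameters can be removed by a vector-valued
maximal inequality.

This is not possible in \eqref{eq:goal}, where the chain depends on the point. Nor
can one apply a Banach-valued L\'epingle inequality, since the other parameters
lead to the space $\ell^\infty$, which has no finite cotype. To our knowledge,
\eqref{eq:goal} has remained open for $d\ge2$, even for the dyadic martingale in
the plane with $p=2$ and any finite $r$.

\subsection{Contributions of this paper}
We solve this problem. Filtrations $(\cF^i_n)_{n\in\Z}$, $i=1,\dots,d$, of
$\sigma$-finite $\sigma$-algebras are said to \emph{commute} if their conditional
expectations satisfy $E^i_mE^j_n=E^j_nE^i_m$ for $i\ne j$. For $n\in\Z^d$ we write
$E_n:=E^1_{n_1}\cdots E^d_{n_d}$.

\begin{thm}\label{thm:intro}
Let $d\ge1$. The estimate \eqref{eq:goal} holds, with a constant depending only on
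$p$, $r$ and $d$, for each of the following families:
\begin{enumerate}[\rm(a)]
\item the martingales $E_nf$ associated with $d$ commuting filtrations;
\item the averages \eqref{eq:rect} over rectangles in $\R^d$;
\item the ergodic averages \eqref{eq:erg}, where $\tau_1,\dots,\tau_d$ are commuting
measure-preserving maps of a $\sigma$-finite measure space.
\end{enumerate}
Without commutation, part {\rm(a)} fails for every $p$ and every finite $r$.
\end{thm}

The three parts follow from Theorem \ref{thm:mart}, Theorem \ref{thm:rect} and
Corollary \ref{cor:erg}, as explained in Section \ref{sec:count}. The negative
statement is Proposition \ref{prop:counter}. We do not address $p=1$ or weighted
estimates.

These results are in fact stronger than \eqref{eq:goal}. They count the jumps in
one parameter while all the others are chosen freely for each jump. As a
consequence, for almost every $x$ and every $r>2$ there are bounded nondecreasing
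functions $\omega_1,\dots,\omega_d$ such that
\begin{equation}\label{eq:holder}
|T_tf(x)-T_sf(x)|\le\sum_{i=1}^d|\omega_i(t_i)-\omega_i(s_i)|^{1/r}
\end{equation}
for \emph{all} $s$ and $t$, comparable or not.

\subsection{About the proof}
The basic expansion of \cite{HLMV} first resolves one variable into martingale
differences. At each of its scales, the remaining variables are then resolved by a
one-parameter system that depends on that scale. Our construction is similar, but
lets the function dictate the dependence. For $d=2$ our building blocks are
\[
(E^2_b-E^2_{b-1})(E^1_{a'}-E^1_a)f,\qquad (a,a']\in\cP_{b-1},
\]
where $\cP_{b-1}$ is a partition of the scales of the first filtration that is
$\cF^2_{b-1}$-measurable. It is in no way adapted to the first filtration. We
refine it whenever one of its intervals contains a jump.

The refinement rule ensures that a fixed proportion of the intervals are created
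with a large increment and are never refined again. These intervals are disjoint.
On each of them, the increment either survives until the last value of $b$, or is
cancelled by the later blocks. Survival is an event with one parameter fewer.
Cancellation requires a large square function, which also has one parameter fewer,
or else a large deviation of a martingale, which is rare enough to be absorbed.

As in \cite{HLMV}, we pass from the dyadic model to $\R^d$ by averaging over random
lattices, a method that goes back to \cite{NTV}. No estimate of \cite{HLMV} is used.
Several auxiliary devices are classical. The separation of large martingale
differences is in the spirit of Davis \cite{Da}, the comparison of averages with
martingales comes from \cite{JKRW,JSW}, and the binary expansion of the side lengths
is the Rademacher--Menshov argument.

\section{Necessity of commutation}

The maximal inequality for $E^1_aE^2_bf$ holds for arbitrary filtrations. The
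following version of the familiar bisection martingale shows that jumps behave
differently.

\begin{prop}\label{prop:counter}
For every $n\ge1$ there are two filtrations of a probability space and a function
with $|f|=1$ such that $u(a,b):=E^1_aE^2_bf$ satisfies $N_{1/4}(u)\ge n/2$ with
probability at least $1/2$.
\end{prop}

\begin{proof}
Let $(x,\epsilon)$ be uniformly distributed on $[0,1)\times\{-1,1\}$, and let
$f=\epsilon$. For $0\le a\le n$, let $\cF^1_a$ be generated by $\epsilon$ and the
dyadic intervals of length $2^{-a}$. For $0\le b\le2^n$, let $\cF^2_b$ be generated
by $x$ and $\epsilon1_{\{x<b2^{-n}\}}$. If $I_a=[x_a,x_a+2^{-a})$ is the dyadic
interval containing $x$, then
\[
u(a,b)=\epsilon\,2^a\,|I_a\cap[0,b2^{-n})|.
\]
The points $s^a=(a,2^nx_a)$ and $t^a=(a,2^nx_{a+1})$, $0\le a<n$, form a chain. We
have $u(s^a)=0$, while $u(t^a)=\epsilon/2$ whenever the $(a+1)$th binary digit of
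$x$ is one. With probability at least $1/2$, this happens for at least $n/2$ values
of $a$.
\end{proof}

Since $V^r\ge\lambda N_\lambda^{1/r}$, this also rules out every variational bound.

\section{Counting jumps}\label{sec:count}

\subsection{Notation}
Throughout, $H$ is a real separable Hilbert space with norm $|\cdot|$, and
$1<p<\infty$. Implicit constants never depend on $H$. We fix an auxiliary exponent
$q=q(p)$ with
\begin{equation}\label{eq:q}
1<q<2,\qquad pq/2>1.
\end{equation}

Let $\I\subset\R$ and $u:\I^d\to H$. For an interval $J=(a,a']$ with $a<a'$ in
$\I$, put
\[
|u(J)|_i:=\sup\{|u(t)-u(s)|:\ s_i=a,\ t_i=a',\ s_j=t_j\text{ for }j\ne i\}.
\]
Let $\cN^i_\lambda(u)$ be the supremum of the cardinalities of finite families of
disjoint intervals $J$ with $|u(J)|_i>\lambda$. With suprema over all finite
disjoint families, also put
\[
V^{r}_i(u):=\sup\Big(\sum_J|u(J)|_i^r\Big)^{1/r},\qquad
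\Phi^i_\lambda(u):=\sup\sum_J|u(J)|_i^q\,1_{\{|u(J)|_i>\lambda\}}.
\]
Changing one coordinate at a time, we see that
\begin{equation}\label{eq:chain}
N_\lambda(u)\le\sum_{i=1}^d\cN^i_{\lambda/d}(u),\qquad
V^r(u)\le\sum_{i=1}^dV^r_i(u).
\end{equation}
Let $\omega_i(a)$ be defined like $V_i^r(u)^r$, but using only intervals contained
in $(-\infty,a]$. Then $|u((a,a'])|_i^r\le\omega_i(a')-\omega_i(a)$, so
\eqref{eq:holder} holds wherever all $V^r_i(Tf)$ are finite.

By symmetry it suffices to consider $i=1$, and we write
$\cN_\lambda:=\cN^1_\lambda$, $\Phi_\lambda:=\Phi^1_\lambda$ and
$|u(J)|:=|u(J)|_1$. The triangle inequality gives
\begin{equation}\label{eq:subadd}
\cN_\lambda\Big(\sum_lu_l\Big)\le\sum_l\cN_{\lambda_l}(u_l)
\qquad\text{if}\quad\sum_l\lambda_l\le\lambda.
\end{equation}

\subsection{Consequences of a jump inequality}
The next lemma is standard; compare \cite{Bo,MSZ}. We will repeatedly use that
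$\|\cdot\|_{p/2}^{\min(1,p/2)}$ is subadditive.

\begin{lem}\label{lem:cons}
Let $\I$ be countable, and let $u_\nu$ be countably many families as above that
depend measurably on a point of a measure space $(\Omega,\mu)$. Suppose that
\[
\Big\|\sum_\nu\cN_\lambda(u_\nu)\Big\|_{p/2}\le\Lambda^2\lambda^{-2}
\qquad\text{for all }\lambda>0.
\]
Then
\begin{enumerate}[\rm(a)]
\item $\|\sum_\nu\Phi_\lambda(u_\nu)\|_{p/2}\lesssim\Lambda^2\lambda^{q-2}$ for all
$\lambda>0$;
\item $\|V^r_1(u_\nu)\|_{L^{p,\infty}}\lesssim\Lambda$ for every $\nu$ and every
$r>2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), use $\Phi_\lambda\le\sum_{j\ge0}(2^{j+1}\lambda)^q\cN_{2^j\lambda}$ and
$q<2$.

For (b), fix $\rho\in(2,r)$ and $\alpha>0$. The set
$\bigcup_{j\ge0}\{\cN_{2^{-j}\alpha}(u_\nu)\ge2^{\rho j}\}$ has measure at most
\[
\sum_{j\ge0}2^{-\rho jp/2}(2^j\Lambda/\alpha)^p\lesssim(\Lambda/\alpha)^p.
\]
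Outside this set no increment exceeds $\alpha$, so
$V_1^r(u_\nu)^r\le\sum_{j\ge1}(2^{1-j}\alpha)^r2^{\rho j}\lesssim\alpha^r$.
\end{proof}

By Lemma \ref{lem:cons}(b), Marcinkiewicz interpolation and \eqref{eq:chain}, the
estimate \eqref{eq:goal} follows once we know that
\begin{equation}\label{eq:goal2}
\|\cN_\lambda(Tf)\|_{p/2}\lesssim\lambda^{-2}\|f\|_p^2
\qquad\text{for all }\lambda>0\text{ and }1<p<\infty.
\end{equation}

\subsection{Martingale inequalities}
Let $(\cF_b)_{b=0}^n$ be one filtration, with conditional expectations $E_b$, and
let $\Delta_b:=E_b-E_{b-1}$. We use Burkholder's inequality
\begin{equation}\label{eq:burk}
\Big\|\Big(\sum_{b=1}^n|\Delta_bf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_{L^p(H)}.
\end{equation}
We also use that $X=\ell^\kappa(H)$, $1<\kappa\le2$, is a UMD space of type
$\kappa$; see \cite{HNVW} for these facts. Thus, for $1<s<\infty$, the operators
$\sum_b\pm\Delta_b$ are uniformly bounded on $L^s(X)$. Moreover, independent random
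signs $\epsilon_b$ satisfy
$(\E\|\sum_b\epsilon_bx_b\|_X^s)^{1/s}\lesssim(\sum_b\|x_b\|_X^\kappa)^{1/\kappa}$.
For arbitrary functions $w_b\in L^s(X)$, adapted or not, we have
\[
\sum_b\Delta_bw_b
=\E\Big[\Big(\sum_b\epsilon_b\Delta_b\Big)\sum_{b'}\epsilon_{b'}w_{b'}\Big].
\]
It follows that
\begin{equation}\label{eq:type}
\Big\|\sum_{b=1}^n\Delta_bw_b\Big\|_{L^s(\ell^\kappa(H))}
\le C_{s,\kappa}
\Big\|\Big(\sum_{b=1}^n\|w_b\|_{\ell^\kappa(H)}^\kappa\Big)^{1/\kappa}\Big\|_s.
\end{equation}

\section{An entangled multiresolution analysis}\label{sec:mra}

This section is deterministic. Fix $n\ge2$, $\lambda>0$ and a finite set $\mathcal C$
of \emph{labels}. An \emph{interval} is now a set $(a,a']=\{a+1,\dots,a'\}$ with
$0\le a<a'\le n$. Suppose that we are given vectors
\[
\Gamma_b(J,c)\in H,\qquad 0\le b\le n,\quad c\in\mathcal C,
\]
that are additive in the interval $J$.

\subsection{Construction of the partitions}
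We define partitions $\cP_b$ of $(0,n]$ into intervals, called \emph{cells}. Some
cells are \emph{marked}, and each marked cell carries one label. We start from
$\cP_{-1}:=\{(0,n]\}$, whose only cell is unmarked.

At step $b=0,\dots,n$, suppose that some current cell $I$ with $\#I\ge2$ contains an
interval $J=(a,a']$ with $|\Gamma_b(J,c)|>\lambda$ for some $c$. Take the first such
triple $(I,J,c)$ in a fixed ordering, and \emph{split} $I$ as follows.
\begin{enumerate}
\item If some one-point interval $U\subset J$ has $|\Gamma_b(U,c)|\ge\lambda/3$, take
the first one. Replace $I$ by $U$ and the at most two components of $I\setminus U$.
Mark $U$ with the label $c$.
\item Otherwise, let $a''>a$ be minimal with $|\Gamma_b((a,a''],c)|\ge\lambda/3$.
This norm is less than $2\lambda/3$, so $a''<a'$ and
$|\Gamma_b((a'',a'],c)|>\lambda/3$. Replace $I$ by $(a,a'']$, $(a'',a']$ and the at
most two components of $I\setminus J$. Mark the first two with the label $c$.
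\end{enumerate}
The other new cells are unmarked. Each splitting increases the number of cells, so
after finitely many repetitions no such triple remains. The partition reached at
that moment is $\cP_b$.

Let $\cM_b$ be the set of pairs $(J,c)$ in which $J$ is a marked cell of $\cP_b$ and
$c$ is its label. The construction has three immediate properties.
\begin{enumerate}[\rm(P1)]
\item The set $\cM_b$ is determined by $\Gamma_0,\dots,\Gamma_b$.
\item Different pairs of $\cM_b$ have disjoint intervals.
\item Suppose that $(J,c)\in\cM_n$ was created at step $b_0$. Then
$|\Gamma_{b_0}(J,c)|\ge\lambda/3$, and $(J,c)\in\cM_b$ if and only if $b\ge b_0$.
\end{enumerate}

\subsection{Counting the cells}
The reason for marking \emph{two} cells in case (2) is that many marked cells must
then survive to the end.

\begin{lem}\label{lem:count}
Let $L:=\#\cM_n$.
\begin{enumerate}[\rm(a)]
\item At most $3L$ cells are marked during the whole construction.
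\item Any family of disjoint intervals $J$ with $\max_{b,c}|\Gamma_b(J,c)|>\lambda$
has at most $6L$ members.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha$ and $\beta$ be the numbers of splittings of the first and second kind.
A one-point cell is never split, so $L\ge\alpha$. Altogether $\alpha+2\beta$ cells
are marked, and at most $\alpha+\beta$ cells are split, so $L\ge\beta$. This proves
(a).

If nothing is ever split, the family in (b) is empty, since $n\ge2$. Otherwise
$L\ge1$, and
\[
\#\cP_n\le1+2\alpha+3\beta\le6L.
\]
Suppose that $|\Gamma_b(J,c)|>\lambda$. Then $J$ is not contained in a cell of
$\cP_b$ having two or more points. Hence $J$ is a one-point cell of $\cP_b$, or it
meets two cells of $\cP_b$. In both cases it contains the right endpoint of a cell of
$\cP_b$, which is also the right endpoint of a cell of $\cP_n$. Disjoint intervals
contain different endpoints, and (b) follows.
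\end{proof}

\section{Multi-parameter martingales}

The induction requires both Hilbert space values and a sum over a sequence of
functions.

\begin{thm}\label{thm:mart}
Suppose that the $d$ filtrations commute. For all $\lambda>0$ and all sequences of
$H$-valued functions $f_\nu$, we have
\[
\Big\|\lambda\Big(\sum_\nu\cN_\lambda(Ef_\nu)\Big)^{1/2}\Big\|_p
\le C_{p,d}\Big\|\Big(\sum_\nu|f_\nu|^2\Big)^{1/2}\Big\|_p.
\]
\end{thm}

\begin{proof}
By monotone convergence and a shift of indices, we may assume that there are finitely
many $\nu$ and that all parameters range over $\{0,\dots,n\}$ with $n\ge2$. We
normalize $\|(\sum_\nu|f_\nu|^2)^{1/2}\|_p=1$ and use induction on $d$.

\subsubsection*{One parameter}
We recall the classical argument. For each $\nu$, let $\theta_0=0$, and let
$\theta_j$ be the first $a>\theta_{j-1}$ with
$|E_af_\nu-E_{\theta_{j-1}}f_\nu|>\lambda/2$, or $\infty$ if there is none. Every
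interval with an increment larger than $\lambda$ contains some $\theta_j$, $j\ge1$.
Hence
\[
\frac{\lambda^2}4\cN_\lambda(Ef_\nu)\le
\sum_{j\ge1}\Big|\sum_{a=1}^n1_{\{\theta_{j-1}<a\le\theta_j\}}\Delta_af_\nu\Big|^2.
\]
The indicators are $\cF_{a-1}$-measurable, and for each $a$ at most one of them is
nonzero. The claim follows from \eqref{eq:type}, with $\kappa=2$ and coordinates
$(\nu,j)$, and \eqref{eq:burk}.

\subsubsection*{Resolution of the last parameter}
Let $d\ge2$. From now on $\cF_b:=\cF^d_b$ and $\Delta_b:=E^d_b-E^d_{b-1}$. We write
$E'$ for the family of products of the first $d-1$ conditional expectations. For an
interval $J=(a,a']$ and a label $c\in\mathcal C:=\{0,\dots,n\}^{d-2}$, put
\[
\Delta_{J,c}:=(E^1_{a'}-E^1_a)E^2_{c_2}\cdots E^{d-1}_{c_{d-1}},\qquad
\Gamma^\nu_b(J,c):=E^d_b\Delta_{J,c}f_\nu.
\]
If $d=2$, there is a single label. By commutation, the differences of this martingale
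are
\[
g^\nu_b(J,c):=\Gamma^\nu_b(J,c)-\Gamma^\nu_{b-1}(J,c)=\Delta_{J,c}\Delta_bf_\nu,
\]
and its last term is $\Delta_{J,c}E^d_nf_\nu$.

At each point and for each $\nu$, we apply the construction of Section \ref{sec:mra}
to $\Gamma^\nu$. By (P1), the resulting sets $\cM^\nu_b$ are $\cF_b$-measurable. Let
$L:=\sum_\nu\#\cM^\nu_n$. Lemma \ref{lem:count}(b) gives
$\sum_\nu\cN_\lambda(Ef_\nu)\le6L$, so it suffices to prove that
\begin{equation}\label{eq:L}
\|L^{1/2}\|_p\lesssim\lambda^{-1}.
\end{equation}
The left side is finite. Indeed, $L$ is bounded and vanishes outside
$\{\max_{\nu,b,J,c}|\Gamma^\nu_b(J,c)|>\lambda\}$, a set of finite measure.

Fix $\delta\in(0,1)$, to be chosen later. We sort the triples $(\nu,J,c)$ with
$(J,c)\in\cM^\nu_n$ into three classes, and let $L_1,L_2,L_3$ be their cardinalities:
\begin{enumerate}
\item those with $|\Gamma^\nu_n(J,c)|>\lambda/6$;
\item those with $\sum_{b=1}^n|g^\nu_b(J,c)|^2>\delta^2\lambda^2$;
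\item those in neither of the previous classes.
\end{enumerate}

\subsubsection*{The first two classes}
Let $Sf_\nu:=(\Delta_bf_\nu)_{b=1}^n$, a function with values in the Hilbert space
$\ell^2_n(H)$. By (P2),
\[
L_1\le\sum_\nu\cN_{\lambda/6}(E'E^d_nf_\nu),\qquad
L_2\le\sum_\nu\cN_{\delta\lambda}(E'Sf_\nu).
\]
The induction hypothesis and \eqref{eq:burk} therefore give
\begin{equation}\label{eq:L12}
\|L_1^{1/2}\|_p+\|L_2^{1/2}\|_p\lesssim(\delta\lambda)^{-1}.
\end{equation}

\subsubsection*{The third class}
For $1\le b\le n$, let $\chi_b(\nu,J,c)$ be the indicator of the event that
\[
(J,c)\in\cM^\nu_{b-1}\qquad\text{and}\qquad
\sum_{1\le b'<b}|g^\nu_{b'}(J,c)|^2\le\delta^2\lambda^2.
\]
This event is $\cF_{b-1}$-measurable. Hence the vector $v_b$ with coordinates
\[
v_b(\nu,J,c):=\chi_b(\nu,J,c)\,g^\nu_b(J,c)
\]
satisfies $\Delta_bv_b=v_b$. We split it coordinatewise as $v_b=v_b'+v_b''$, where
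$v_b'$ retains the coordinates of norm at most $\delta\lambda$. Then
\[
Z:=\sum_bv_b=Z'+Z'',\qquad Z':=\sum_b\Delta_bv_b',\qquad Z'':=\sum_b\Delta_bv_b''.
\]

Let $(\nu,J,c)$ belong to the third class, and let $b_0$ be the step at which $J$ was
created. By (P3), and since the triple is not in the second class,
$\chi_b(\nu,J,c)=1$ exactly for $b>b_0$. Thus
\[
|Z(\nu,J,c)|=|\Gamma^\nu_n(J,c)-\Gamma^\nu_{b_0}(J,c)|
\ge\frac\lambda3-\frac\lambda6=\frac\lambda6.
\]
The corresponding coordinate of $Z'$ or of $Z''$ has norm at least $\lambda/12$, and
so
\begin{equation}\label{eq:L3}
L_3\le(12/\lambda)^2\|Z'\|_{\ell^2(H)}^2+(12/\lambda)^q\|Z''\|_{\ell^q(H)}^q.
\end{equation}

\subsubsection*{Small differences}
Fix a point and a coordinate $(\nu,J,c)$, and consider the last $b$, if any, with
$\chi_b(\nu,J,c)=1$. The terms before it contribute at most $\delta^2\lambda^2$ to
$\sum_b|v'_b(\nu,J,c)|^2$, and so does the last term. By Lemma \ref{lem:count}(a), at
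most $3L$ coordinates contribute at all. Hence
\[
\sum_b\|v_b'\|_{\ell^2(H)}^2\le6\delta^2\lambda^2L.
\]
By \eqref{eq:type} with $s=p$ and $\kappa=2$,
\begin{equation}\label{eq:small}
\|Z'\|_{L^p(\ell^2(H))}\le C_p\,\delta\lambda\,\|L^{1/2}\|_p.
\end{equation}

\subsubsection*{Large differences}
The nonzero coordinates of $v_b''$ have norm larger than $\delta\lambda$. For fixed
$\nu$ and $b$, their intervals are disjoint by (P2). Thus
\[
\sum_b\|v_b''\|_{\ell^q(H)}^q\le\sum_{\nu,b}\Phi_{\delta\lambda}(E'\Delta_bf_\nu).
\]
Apply the induction hypothesis to the sequence $(\Delta_bf_\nu)_{\nu,b}$ of
$H$-valued functions. By \eqref{eq:burk}, the assumption of Lemma \ref{lem:cons}
holds for the families $E'\Delta_bf_\nu$, with $\Lambda\lesssim1$. In view of
\eqref{eq:q}, we may use \eqref{eq:type} with $s=pq/2$ and $\kappa=q$. We obtain
\begin{equation}\label{eq:large}
\big\|\,\|Z''\|_{\ell^q(H)}^q\big\|_{p/2}
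\lesssim\Big\|\sum_{\nu,b}\Phi_{\delta\lambda}(E'\Delta_bf_\nu)\Big\|_{p/2}
\lesssim(\delta\lambda)^{q-2}.
\end{equation}

\subsubsection*{Conclusion}
Since $L\le L_1+L_2+L_3$, the estimates \eqref{eq:L12} through \eqref{eq:large} give
\[
\|L^{1/2}\|_p\le C_{p,d}\big(\delta^{-1}+\delta^{q/2-1}\big)\lambda^{-1}
+12\,C_p\,\delta\,\|L^{1/2}\|_p.
\]
We choose $\delta$ so that $12C_p\delta\le1/2$ and absorb the last term. This proves
\eqref{eq:L}.
\end{proof}

\section{Dyadic representation of the averages}

\subsection{Random lattices}
For $\sigma\in\{0,1\}^\Z$, consider the dyadic lattice in $\R$ whose intervals of
length $2^k$ are the standard ones translated by $\sum_{j<k}2^j\sigma_j$. Let
$E^\sigma_k$ be the operator of averaging over these intervals. If the $\sigma_j$ are
independent fair bits, then $x$ and $y$ lie in the same interval of length $2^k$ with
probability $(1-2^{-k}|x-y|)_+$. Therefore
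\begin{equation}\label{eq:tent}
\E_\sigma E^\sigma_kg=P_kg,\qquad
P_kg(x):=\int_\R2^{-k}(1-2^{-k}|x-y|)_+\,g(y)\ud y.
\end{equation}
For $S\subset\{1,\dots,d\}$ and $k\in\Z^S$, let $P^S_k$ be the operator on $\R^d$ that
applies $P_{k_i}$ in each variable $x_i$ with $i\in S$.

\begin{prop}\label{prop:tent}
If $1\in S$ and $g\in L^p(\R^d;H)$, then
$\|\cN_\lambda(P^Sg)\|_{p/2}\lesssim\lambda^{-2}\|g\|_p^2$.
\end{prop}

\begin{proof}
Choose independent lattices in the variables $x_i$, $i\in S$. Let $u^\sigma(k)$ be the
result of applying the corresponding averaging operators to $g$. After replacing $k$
by $-k$, which does not affect $\cN_\lambda$, this is a martingale for commuting
filtrations. Theorem \ref{thm:mart} and Lemma \ref{lem:cons}(a) give
\[
\|\Phi_\lambda(u^\sigma)\|_{p/2}\lesssim\lambda^{q-2}\|g\|_p^2
\]
uniformly in $\sigma$. By \eqref{eq:tent}, $P^S_kg=\E_\sigma u^\sigma(k)$ almost
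everywhere. At such a point, any interval with $|P^Sg(J)|>2\lambda$ satisfies
\[
\lambda\le\E_\sigma\big[\,|u^\sigma(J)|\,1_{\{|u^\sigma(J)|>\lambda\}}\big].
\]
Taking the $\ell^q$ norm over a disjoint family of such intervals, we get
\[
\lambda\,\cN_{2\lambda}(P^Sg)^{1/q}\le\E_\sigma\big[\Phi_\lambda(u^\sigma)^{1/q}\big].
\]
Now take $L^{pq/2}$ norms and use Minkowski's inequality. This yields
$\lambda^q\|\cN_{2\lambda}(P^Sg)\|_{p/2}\lesssim\lambda^{q-2}\|g\|_p^2$.
\end{proof}

\subsection{Resolution of the averages}
We first work on $\R$. For $t>0$, define $k(t)\in\Z$ by $2^{k(t)}\le t<2^{k(t)+1}$.
For $l\ge0$, let $\cI_l$ be the partition of $(0,\infty)$ obtained by cutting each
$[2^k,2^{k+1})$ into $2^l$ equal half-open intervals. Let $I_l(t)\in\cI_l$ be the one
containing $t$. Define
\[
D_I:=\begin{cases}
A_{2^k}-P_k,& I=[2^k,2^{k+1})\in\cI_0,\\
A_{\min I}-A_{\min\widehat I},& I\in\cI_l,\ l\ge1,
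\end{cases}
\]
where $\widehat I\in\cI_{l-1}$ is the interval containing $I$. For a dyadic rational
$t$, we have the finite telescoping sum
\begin{equation}\label{eq:tele}
A_t=P_{k(t)}+\sum_{l\ge0}D_{I_l(t)}.
\end{equation}
The following estimate is proved in Section \ref{sec:err}.

\begin{lem}\label{lem:sq}
There is $\eps=\eps(p)>0$ such that, for all $l\ge0$ and $f\in L^p(\R;\ell^2)$,
\[
\Big\|\Big(\sum_{I\in\cI_l}|D_If|^2\Big)^{1/2}\Big\|_p\lesssim2^{-\eps l}\|f\|_p.
\]
\end{lem}

\begin{thm}\label{thm:rect}
The averages \eqref{eq:rect} satisfy \eqref{eq:goal2}.
\end{thm}

\begin{proof}
Since $t\mapsto A_tf(x)$ is continuous, we may restrict all $t_i$ to dyadic rationals.
Applying \eqref{eq:tele} in each variable gives
\[
A_tf=\sum_{S\subset\{1,\dots,d\}}\ \sum_{l\in\{0,1,\dots\}^{S^c}}u_{S,l}(t),\qquad
u_{S,l}(t):=P^S_{k(t)}\,g_{I(t)}.
\]
Here $k(t)=(k(t_i))_{i\in S}$ and $I(t)=(I_{l_i}(t_i))_{i\notin S}$. For
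$I\in\prod_{i\notin S}\cI_{l_i}$, the function $g_I$ is obtained from $f$ by applying
$D_{I_i}$ in each variable $x_i$ with $i\notin S$.

Fix $S$ and $l$, and let $|l|:=\sum_il_i$. By Lemma \ref{lem:sq} and Fubini's theorem,
the $\ell^2$-valued function $g=(g_I)_I$ satisfies
$\|g\|_p\lesssim2^{-\eps|l|}\|f\|_p$. We claim that
\begin{equation}\label{eq:piece}
\|\cN_\lambda(u_{S,l})\|_{p/2}\lesssim\lambda^{-2}2^{-2\eps|l|}\|f\|_p^2
\qquad\text{for all }\lambda>0.
\end{equation}

Suppose that $1\in S$. If $s$ and $t$ differ only in the first coordinate, then
$I(s)=I(t)$. Hence $u_{S,l}(t)-u_{S,l}(s)$ is one coordinate of
$P^S_{k(t)}g-P^S_{k(s)}g$. Since $k(\cdot)$ is nondecreasing, it follows that
$\cN_\lambda(u_{S,l})\le\cN_\lambda(P^Sg)$. Proposition \ref{prop:tent} with
$H=\ell^2$ gives \eqref{eq:piece}.

Suppose that $1\notin S$. Then $u_{S,l}$ depends on $t_1$ only through $I_{l_1}(t_1)$,
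and
\[
|u_{S,l}(t)|\le h\big(I_{l_1}(t_1)\big),\qquad
h(I_1)^2:=\sum_{I'}\sup_k|P^S_kg_{(I_1,I')}|^2.
\]
Consider disjoint intervals $(a,a']$ with nonzero increments. Each of them has
$I_{l_1}(a)\ne I_{l_1}(a')$. Therefore the intervals $I_{l_1}(a)$ are all different,
and so are the intervals $I_{l_1}(a')$. Consequently
\[
\lambda^2\cN_\lambda(u_{S,l})\le4\sum_{I_1}h(I_1)^2=4\sum_I\sup_k|P^S_kg_I|^2.
\]
Each $P_k$ is dominated by the Hardy--Littlewood maximal operator, which is bounded on
$L^p(\R;\ell^2)$ by the Fefferman--Stein inequality \cite[Section 5.6]{Gr}. Applying
this in each variable of $S$ gives \eqref{eq:piece}.

Finally, let $\lambda_{S,l}:=c\lambda2^{-\eps|l|/2}$, where $c=c(p,d)$ is so small
that these numbers have sum at most $\lambda$. By \eqref{eq:piece},
\[
\|\cN_{\lambda_{S,l}}(u_{S,l})\|_{p/2}\lesssim2^{-\eps|l|}\lambda^{-2}\|f\|_p^2,
\]
and the theorem follows from \eqref{eq:subadd}.
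\end{proof}

\begin{cor}\label{cor:erg}
If the measure-preserving maps $\tau_i$ commute, then the averages \eqref{eq:erg}
satisfy \eqref{eq:goal2}.
\end{cor}

\begin{proof}
We use Calder\'on's transference principle \cite{Cal}. Restrict the parameters to
$m_i\le K$, let $R$ be a large integer, and write
$\tau^n:=\tau_1^{n_1}\circ\dots\circ\tau_d^{n_d}$. For a point $x$ of the measure
space, define on $\R^d$
\[
F_x:=\sum_{n\in\{0,\dots,R+K-1\}^d}f(\tau^nx)\,1_{n+[1/2,1)^d}.
\]
For $n\in\{0,\dots,R-1\}^d$ and $y\in n+[0,1/2)^d$, we have
$A_mF_x(y)=2^{-d}B_mf(\tau^nx)$. Theorem \ref{thm:rect} therefore gives
\[
\sum_{n\in\{0,\dots,R-1\}^d}\lambda^p\cN_\lambda(Bf)(\tau^nx)^{p/2}
\lesssim\sum_{n\in\{0,\dots,R+K-1\}^d}|f(\tau^nx)|^p.
\]
Integrate in $x$, divide by $R^d$, and let first $R\to\infty$ and then $K\to\infty$.
\end{proof}

\section{Estimates of the error terms}\label{sec:err}

\begin{proof}[Proof of Lemma \ref{lem:sq}]
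By the Khintchine--Kahane inequality, a bounded linear operator $L^p\to L^p(\ell^2)$
extends to $\ell^2$-valued functions with a comparable norm. So let $f$ be scalar. We
may also restrict to finitely many intervals $I$.

Let $I\in\cI_l$ be one of the $2^l$ intervals contained in $[2^k,2^{k+1})$. Then $D_I$
is convolution with a kernel $K_I$ that is supported in $[-2^{k+1},2^{k+1}]$ and
satisfies
\[
\int K_I=0,\qquad\|K_I\|_1\le2^{1-l},\qquad\operatorname{Var}(K_I)\le2^{2-k},
\]
where $\operatorname{Var}$ denotes total variation. It follows that
\[
|\widehat{K_I}(\xi)|\lesssim\min\big\{2^{-l}2^k|\xi|,\ 2^{-l},\ (2^k|\xi|)^{-1}\big\},
\]
and hence $\sum_{I\in\cI_l}|\widehat{K_I}(\xi)|^2\lesssim(l+1)2^{-l}$. By Plancherel's
theorem, the operator $f\mapsto(D_If)_{I\in\cI_l}$ maps $L^2$ to $L^2(\ell^2)$ with
norm $\lesssim(l+1)^{1/2}2^{-l/2}$.

The same three properties give, for $y\ne0$,
\[
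\int_{|x|>2|y|}\sum_{I\in\cI_l}|K_I(x-y)-K_I(x)|\ud x
\lesssim\sum_{k:\,2^{k+1}\ge|y|}2^l\min\{2^{-l},2^{-k}|y|\}\lesssim l+1.
\]
Thus the $\ell^2$-valued kernel satisfies H\"ormander's condition with constant
$\lesssim l+1$. By the vector-valued Calder\'on--Zygmund theorem
\cite[Section 5.6]{Gr}, the operator maps $L^s$ to $L^s(\ell^2)$ with norm at most
$C_s(l+1)$ for every $1<s<\infty$. Interpolation with the $L^2$ estimate completes the
proof.
\end{proof}

\end{document}
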